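\documentclass[12pt, reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\Sp}{Sp}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}

\title{On low-dimensional actions of mapping class groups by homeomorphisms}
\author{Claude}
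\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that for $g=3^a+1$ with $a\ge 12$, the mapping class group of the closed surface of genus $g$ has no nontrivial action by homeomorphisms on a sphere of dimension less than $2g-1$ or on a Euclidean space of dimension less than $2g$. Both bounds are sharp. For arbitrary genus we obtain the right order of growth on all manifolds: if $g\ge 15d+3$, then an action on a $d$-manifold is trivial as soon as it is trivial on mod $2$ homology.
\end{abstract}
\maketitle

\section{introduction}
Let $S_g$ be the closed oriented surface of genus $g\ge 3$, and let
\[
\Mod(S_g):=\pi_0(\Homeo_+(S_g))
\]
be its mapping class group. All actions in this paper are by homeomorphisms. The group $\Mod(S_g)$ acts linearly on $H_1(S_g;\R)=\R^{2g}$, and hence on the sphere of rays $\Sph^{2g-1}$. Our first result says that for infinitely many $g$, no smaller sphere or Euclidean space carries a nontrivial action.

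\begin{thm}\label{main}
Let $g=3^a+1$ with $a\ge 12$. Every action of $\Mod(S_g)$ on $\Sph^n$ with $n<2g-1$, or on $\R^n$ with $n<2g$, is trivial.
\end{thm}

Our second result gives a linear bound for every genus and every manifold. Manifolds are Hausdorff and second countable. They may be non-compact and may have boundary.

\begin{thm}\label{linear}
Let $M$ be a manifold of dimension $d$ and let $g\ge 15d+3$. If an action of $\Mod(S_g)$ on $M$ is trivial on $H_*(M;\F_2)$, then it is trivial. In particular, every homomorphism from $\Mod(S_g)$ to the group of homeomorphisms of $M$ homotopic to the identity is trivial.
\end{thm}

\begin{cor}\label{betti}
Let $M$ be a manifold of dimension $d$ whose mod $2$ Betti numbers are all at most $g$. If $g\ge 15d+3$, then every action of $\Mod(S_g)$ on $M$ is trivial.
\end{cor}

Some hypothesis on homology is needed. The finite quotients of $\Mod(S_g)$ act on closed surfaces, and $\Mod(S_g)$ acts faithfully on the unit tangent bundle of $S_g$; see \cite{Sou}. We do not know whether Theorem \ref{main} holds in every genus. In general, Theorem \ref{linear} places the least dimension of a sphere with a nontrivial action between $(g-3)/15$ and $2g-1$.

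\para{Historic remark}
Markovic \cite{Mar} proved that $\Mod(S_g)$ does not lift to $\Homeo_+(S_g)$ when $g$ is large, and Chen \cite{Chen} treated braid groups and gave a new proof for all $g\ge 2$; see \cite{MaT} for a survey. The Zimmer program suggests the wider problem of finding the manifolds on which $\Mod(S_g)$ acts at all. For complex linear representations, the least nontrivial dimension is $2g$ by Franks--Handel \cite{FH} and Korkmaz \cite{Kor}. For homeomorphisms of spheres, the sharp bound was found by Bridson--Vogtmann \cite{BV} for $\mathrm{SL}_n(\Z)$ and $\mathrm{SAut}(F_n)$, and by Zimmermann \cite{Zim} for $\Sp_{2g}(\Z)$. These proofs apply Smith theory to elementary abelian subgroups whose rank grows linearly. Mapping class groups have no such subgroups.

Chen--Salter \cite{CS} found global fixed points for actions of $\Mod(S_g)$ on Euclidean spaces of small dimension. The closest earlier result is due to Chen--Lanier \cite{CL}. They used finite subgroups to show that for each $n$, only finitely many of the groups $\Mod(S_g)$ act nontrivially on $\Sph^n$. No single finite subgroup can give a linear bound. Indeed, a group of order $N$ has a faithful representation with at most $\log_2N$ irreducible summands, each of dimension at most $\sqrt N$, and here $N\le 84(g-1)$. In the other direction, Wang \cite{Wang} has recently constructed a faithful action of $\Mod(S_g)$ on $\Sph^{2g-1}$.

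\para{Idea of the proof}
In both theorems, homological stability takes the place of the missing finite subgroups.

For Theorem \ref{linear}, we adjoin a square root of the boundary twist to the mapping class group of a large subsurface. By stability, the resulting extension of index $2$ behaves like the antipodal map of a sphere of high dimension. A Borsuk--Ulam argument then produces a global fixed point in the complement of the set of global fixed points, unless that complement is empty.

For Theorem \ref{main}, we study the codimension of the fixed set in $\Sph^n$ of an element of order $3$, as a function of its numbers of fixed points on $S_g$. The Madsen--Weiss theorem and $K$-theory show that suitable $k$th differences of this function are divisible by $3^k$. They are also at most $2^kg$ in size, and this forces the function to be affine. We then identify its coefficients and apply Borel's formula. This uses only the first $O(\log g)$ degrees of the stable range, which is why $n$ can lie far beyond that range.

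\para{Connection with earlier work}
A root of a boundary twist has finite order once the twist is made trivial. Chen \cite{Chen} exploits this on surfaces by collapsing a minimal decomposition. In Section 2 we use the same roots, but we restrict to fixed points of the twist, which makes sense in every dimension.

Several tools in Section 4 are classical. Cyclic group actions on surfaces were used to probe the stable mapping class group by Madsen--Tillmann \cite{MT} and Galatius--Madsen--Tillmann \cite{GMT}. Our invariant of spherical fibrations comes from the cannibalistic classes of Adams and Bott \cite{Ad}; compare the computation of $J$-groups of lens spaces in \cite{KMT}. The comparison between divisibility and size of differences is familiar from the theory of pseudo-polynomials \cite{Hall}.

\para{Structure of the paper}
Section 2 contains the proofs of Theorem \ref{linear} and Corollary \ref{betti}. In Section 3, we recall Smith theory and deduce Theorem \ref{main} from a formula for codimensions of fixed sets. That formula is proved in Section 4. Throughout, $G$ denotes $\Mod(S_g)$.

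\section{a borsuk--ulam argument}
In this section, we prove Theorem \ref{linear}. Homology and cohomology have coefficients in $\F_2$ unless we say otherwise. We call a $G$-space \emph{homologically trivial} if $G$ acts trivially on its homology. After passing to a component of the interior, we may assume that $M$ is a connected, homologically trivial manifold without boundary, and that $d\ge 1$.

\subsection{Subsurfaces and roots}
By a \emph{subsurface} we mean a compact connected subsurface $Y\subset S_g$ with one boundary component and genus between $1$ and $g-1$. Write $Y^c$ for the complementary subsurface, $G_Y<G$ for the mapping class group of $Y$, and $T_{\partial Y}$ for the twist about the boundary. The groups $G_Y$ and $G_{Y^c}$ commute, and their intersection is $\langle T_{\partial Y}\rangle\cong\Z$. The group $G_Y$ is generated by twists about non-separating curves, which are all conjugate in $G_Y$. The group $G$ is perfect, and so is $G_Y$ when $Y$ has genus at least $3$. See \cite{FM} for these facts. By Wajnryb \cite{Waj}, $G_Y$ is generated by two elements.

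We use Harer's theorem \cite{Har} with the range due to Boldsen \cite{Bol} and Randal-Williams \cite{RW}; see \cite[Theorems 1.1 and 1.2]{Wahl}.

\begin{thm}[Homological stability]\label{harer}
If $Y$ has genus $h$, then $H_j(G_Y;\Z)\to H_j(G;\Z)$ is an isomorphism for $3j\le 2h-2$.
\end{thm}

\begin{defn}[Roots]
A \emph{root} for $Y$ is an element $u\in G_{Y^c}$ with $u^2=T_{\partial Y}$.
\end{defn}

Suppose that $Z\subset Y^c$ is a subsurface whose genus is at most half the genus of $Y^c$. Then there is a root $u$ for $Y$ such that $u(Z)$ is disjoint from $Z$. To see this, take an involution of $Y^c$ which rotates the boundary by $\pi$ and exchanges $Z$ with a disjoint copy of $Z$, the remaining handles being placed along the axis. Then undo the rotation of the boundary by a half twist in a collar.

Given a root $u$, the group $Q:=\langle G_Y,u\rangle$ contains $G_Y$ with index $2$. Let $\chi\in H^1(Q)$ be the corresponding class. We use the same letter for its pullbacks.

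\subsection{An acyclic model}
We form Borel constructions using the following space instead of $EG$. Let $BG\to BG^+$ be the plus construction. The space $BG^+$ is simply connected, and the homotopy fiber of this map is acyclic. Let $E$ be the connected $G$-cover of that fiber. Thus $G$ acts freely on $E$, and for every subgroup $K<G$, the quotient $E/K$ is the homotopy fiber of $BK\to BG^+$.

\begin{lem}\label{height}
Let $Y$ have genus $h$ and let $u$ be a root for $Y$. If $2h\ge 3k+2$, then $\chi^k\neq 0$ in $H^k(E/Q)$.
\end{lem}
\begin{proof}
By Theorem \ref{harer}, the map $BG_Y\to BG^+$ is an isomorphism on homology in degrees at most $k$. Let $j\ge 1$ be the least degree in which its connected fiber $E/G_Y$ has nonzero homology. The Serre exact sequence
\[
H_{j+1}(G_Y)\to H_{j+1}(G)\to H_j(E/G_Y)\to H_j(G_Y)\to H_j(G)
\]
shows that $j\ge k$. Hence the transfer $H^i(E/G_Y)\to H^i(E/Q)$ of the double cover is zero for all $i<k$. By the Gysin sequence, multiplication by $\chi$ is injective on $H^i(E/Q)$ for $i<k$.
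\end{proof}

\begin{lem}\label{product}
Let $W$ be a non-empty, homologically trivial $G$-space. Then the inclusion of a fiber $W\to E\times_GW$ is an isomorphism on homology. For every subgroup $K<G$, the map $H^*(E/K)\to H^*(E\times_KW)$ is injective.
\end{lem}
\begin{proof}
The first statement follows from the Serre spectral sequence, since $E/G$ is acyclic. Consequently,
\[
E\times_KW\to (E/K)\times(E\times_GW)
\]
is a map of bundles over $E/K$ which is a homology isomorphism on fibers. It is therefore a homology isomorphism, and the second statement follows.
\end{proof}

Let $\mathcal{C}\subset M\times M$ be the complement of the diagonal. Let $\mathcal{P}$ be its quotient by the flip, that is, the space of unordered pairs of distinct points. Put $U:=M-\Fix(G)$.

\begin{lem}\label{trivial}
The $G$-spaces $U$ and $\mathcal{P}$ are homologically trivial.
\end{lem}
\begin{proof}
Suppose that $A'\to A\to A''$ is an exact sequence of $G$-modules and that the outer terms are trivial. Then $G$ acts on $A$ through an abelian group. Since $G$ is perfect, $A$ is trivial.

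By Alexander duality, $H_j(M,U)\cong\check H_c^{d-j}(\Fix(G))$. This isomorphism is natural because the coefficients are $\F_2$, so $H_j(M,U)$ is a trivial module. The exact sequence of the pair gives the claim for $U$.

In the same way, $H_j(M\times M,\mathcal{C})\cong H_c^{2d-j}(M)\cong H_{j-d}(M)$ is trivial. So is $H_j(M\times M)$, and hence so is $H_j(\mathcal{C})$. The claim for $\mathcal{P}$ follows by induction on $j$ from the Gysin sequence $H_j(\mathcal{C})\to H_j(\mathcal{P})\to H_{j-1}(\mathcal{P})$.
\end{proof}

\begin{lem}\label{pairs}
Let $u$ be a root for $Y$ and let $W$ be a $Q$-space. Suppose that $f_1,f_2:W\to M$ are continuous $G_Y$-equivariant maps such that for all $x\in W$,
\[
f_1(x)\neq f_2(x),\qquad uf_1(x)=f_2(ux),\qquad uf_2(x)=f_1(ux).
\]
Then $\chi^{2d}=0$ in $H^*(E\times_QW)$.
\end{lem}
\begin{proof}
Let $t\in H^1(E\times_G\mathcal{P})$ be the class of the double cover $E\times_G\mathcal{C}$. The space $\mathcal{P}$ is a connected non-compact $2d$-manifold, so $H^{2d}(\mathcal{P})=0$. By Lemmas \ref{product} and \ref{trivial}, we have $t^{2d}=0$.

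The map $x\mapsto\{f_1(x),f_2(x)\}$ is $Q$-equivariant, so it induces a map $E\times_QW\to E\times_G\mathcal{P}$. The elements of $Q$ which preserve the order of the pair are exactly those of $G_Y$. Therefore $t$ pulls back to $\chi$.
\end{proof}

\subsection{The proof of Theorem \ref{linear}}
We first show that a fixed point of a moderately large subsurface group is a global fixed point.

\begin{prop}\label{global}
If $g\ge 15d+3$ and $Y$ has genus $3d+1$, then $\Fix(G_Y)=\Fix(G)$.
\end{prop}
\begin{proof}
Let $x\in\Fix(G_Y)$ and let $u$ be a root for $Y$. The point $ux$ is also fixed by $G_Y$, and $u^2x=x$. If $ux\neq x$, then Lemma \ref{pairs} applies to a one-point space $W$, with $f_1=x$ and $f_2=ux$. It gives $\chi^{2d}=0$ in $H^*(E/Q)$, contrary to Lemma \ref{height}. So every root for $Y$ fixes $x$.

The roots generate a normal subgroup $N$ of $G_{Y^c}$. Choose a subsurface $Z\subset Y^c$ of genus $3$ and a root $u$ which moves $Z$ off itself. For $b\in G_Z$, the element $b\cdot ub^{-1}u^{-1}$ lies in $N$, and its second factor commutes with $G_Z$. Taking commutators with elements of $G_Z$, we find that $N\supset[G_Z,G_Z]=G_Z$. Thus $N$ contains a non-separating twist, and so $N=G_{Y^c}$. We have shown that
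\[
\Fix(G_Y)\subset\Fix(G_{Y^c}).
\]

Now place the handles of $S_g$ in a row so that $Y$ consists of the first $3d+1$, and let $Y_1\subset Y^c$ consist of the last $3d+1$. Then $x$ is fixed by $G_{Y_1}$. By the same inclusion for $Y_1$, it is fixed by $G_{Y_1^c}$. Each curve in the Lickorish generating set \cite[Chapter 4]{FM} is disjoint from $Y$ or from $Y_1$. So $G_{Y^c}$ and $G_{Y_1^c}$ generate $G$, and $x\in\Fix(G)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{linear}]
Let $Y$ have genus $9d+1$. Since $Y^c$ has genus at least $6d+2$, there are a subsurface $Z\subset Y^c$ of genus $3d+1$ and a root $u$ for $Y$ which moves $Z$ off itself. Let $b_1,b_2$ generate $G_Z$. Put $b_3=b_1b_2$ and $b_i'=ub_iu^{-1}$, and define
\[
W_i:=\{x\in U: b_ix\neq b_i'x\},\qquad i=1,2,3.
\]
The elements $b_i$ and $b_i'$ commute with $G_Y$. We have $ub_i=b_i'u$, and also $ub_i'=b_iu$ because $u^2$ commutes with $b_i$. Hence $W_i$ is an open $Q$-invariant set, and Lemma \ref{pairs} applies with $f_1=b_i$ and $f_2=b_i'$. So $\chi^{2d}$ vanishes on each $E\times_QW_i$.

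We claim that the three sets $W_i$ cover $U$. Suppose that $x\in U$ lies in none of them. Then its stabilizer contains the elements $c_i=b_i^{-1}b_i'$. Since the $b_i'$ commute with $G_Z$, we have
\[
c_1c_2c_3^{-1}=b_1^{-1}b_2^{-1}b_1b_2,
\]
and conjugation by $c_i$ acts on $G_Z$ as conjugation by $b_i^{-1}$. So the stabilizer contains the normal closure of this commutator in $G_Z$, which is $[G_Z,G_Z]=G_Z$. By Proposition \ref{global}, $x\in\Fix(G)$. This contradicts $x\in U$ and proves the claim.

Taking the product of the three relative classes, we obtain $\chi^{6d}=0$ in $H^*(E\times_QU)$. On the other hand, $\chi^{6d}\neq 0$ in $H^*(E/Q)$ by Lemma \ref{height}. By Lemmas \ref{product} and \ref{trivial}, this is possible only if $U$ is empty.
\end{proof}

\begin{proof}[Proof of Corollary \ref{betti}]
By Kielak--Pierro \cite{KP}, every nontrivial quotient of $G$ has order at least $|\Sp_{2g}(\F_2)|$. This number exceeds $2^{g^2}>|\mathrm{GL}_g(\F_2)|$. Hence $G$ acts trivially on each $H_j(M)$, and Theorem \ref{linear} applies.
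\end{proof}

\section{the sharp bound}
In this section, we prove Theorem \ref{main}. From now on,
\[
g=3^a+1\ \text{ with } a\ge 12,\qquad T:=3^{a-2}=(g-1)/9,\qquad \zeta:=e^{2\pi i/3}.
\]
An action on $\R^n$ extends to an action on $\Sph^n$ with a global fixed point. So we fix an action of $G$ on $\Sph^n$ with $n\le 2g-1$. We regard finite groups of orientation-preserving diffeomorphisms of $S_g$ as subgroups of $G$.

\subsection{Smith theory}
The following theorem is due to Smith and Borel; see \cite[Chapters III, IV and XIII]{Bor}. Cohomology of fixed sets is \v Cech cohomology, and the empty set counts as a sphere of dimension $-1$.

\begin{thm}[Smith--Borel]\label{smith}
Let $V$ be an elementary abelian $3$-group acting on a compact, finite-dimensional metric space with the mod $3$ cohomology of an $r$-sphere. For each $K\le V$, the set $\Fix(K)$ has the mod $3$ cohomology of a sphere of some dimension $n(K)$. The number $r-n(K)$ is even and non-negative. Moreover,
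\[
r-n(V)=\sum_{[V:H]=3}\big(n(H)-n(V)\big).
\]
\end{thm}

Let $\sigma$ be a diffeomorphism of $S_g$ of order $3$. Using its action on $\Sph^n$, we define
\[
m(\sigma):=\tfrac12\big(n-n(\langle\sigma\rangle)\big).
\]
This is an integer with $0\le m(\sigma)\le g$. If $m(\sigma)=0$, then $\sigma$ acts trivially, because a proper closed subset of $\Sph^n$ has no reduced cohomology in degree $n$.

Let $r_1(\sigma)$ and $r_2(\sigma)$ be the numbers of fixed points on $S_g$ at which the derivative of $\sigma$ is $\zeta$ and $\zeta^2$ respectively. Let $h(\sigma)$ be the genus of $S_g/\langle\sigma\rangle$.

\begin{defn}[Admissible elements]
We say that $\sigma$ is \emph{admissible of type} $(i,j)$ if $r_1(\sigma)=9i$ and $r_2(\sigma)=9j$ for integers $i$ and $j$.
\end{defn}

For such an element, the Riemann--Hurwitz formula gives $h(\sigma)=1+3(T-i-j)$, that is,
\begin{equation}\label{RH}
g-h(\sigma)=3(2T+i+j).
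\end{equation}
So the type lies in the triangle
\[
D:=\{(i,j)\in\Z^2: i\ge0,\ j\ge 0,\ i+j\le T\}.
\]
Every point of $D$ occurs. Indeed, the prescribed monodromies around the branch points sum to zero in $\Z/3$, and the base has positive genus, so there is a connected cyclic cover with these data.

For the linear action on $H_1(S_g;\R)$, we have $m(\sigma)=g-h(\sigma)$. The next theorem says that every action obeys a similar formula.

\begin{thm}\label{key}
There are integers $v$ and $w$ such that every admissible $\sigma$ satisfies
\[
m(\sigma)=v\big(g-h(\sigma)\big)+w(g-1).
\]
\end{thm}

We prove Theorem \ref{key} in Section 4, after first showing how it is used.

\subsection{The proof of Theorem \ref{main}}
\begin{proof}
Suppose that the action is nontrivial. By Lanier--Margalit \cite{LM}, every nontrivial periodic mapping class other than a hyperelliptic involution normally generates $G$. So $m(\sigma)>0$ for every $\sigma$ of order $3$, and $(v,w)\neq(0,0)$.

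Let $V=(\Z/3)^3$. Consider the $V$-cover of the $2$-sphere with $T+3$ branch points whose monodromies are
\[
(1,1,0),\quad(1,-1,0),\quad(1,0,1),\quad(1,0,-1),
\]
together with $T-1$ copies of $(1,0,0)$. These vectors generate $V$, and their sum is zero because $3$ divides $T$. By Riemann--Hurwitz, the cover has genus $9T+1=g$. Each branch point has $9$ preimages with the same stabilizer and rotation, so every nontrivial $\sigma\in V$ is admissible.

Let $H$ range over the $13$ subgroups of index $3$ in $V$. Write $g_H$ for the genus of $S_g/H$, and put
\[
m_H:=\tfrac12\big(n(H)-n(V)\big)\ge 0.
\]
We apply Theorem \ref{smith} to $V$ acting on $\Sph^n$ and to $V/\langle\sigma\rangle$ acting on $\Fix(\sigma)$, and subtract. This gives the first of the identities
\[
m(\sigma)=\sum_{H\not\ni\sigma}m_H,\qquad g-h(\sigma)=\sum_{H\not\ni\sigma}g_H,\qquad g-1=\sum_{H\not\ni\sigma}T.
\]
The second comes from the decomposition of $H_1(S_g;\R)$ as a representation of $V$, which also gives $\sum_Hg_H=g$. The third holds because $\sigma$ lies outside exactly $9$ of the subgroups $H$.

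Two distinct subgroups of order $3$ both lie outside exactly $6$ of the $H$. So the $13\times13$ matrix of this linear system has a Gram matrix with $9$ on the diagonal and $6$ elsewhere, and it is invertible. Theorem \ref{key} now yields
\begin{equation}\label{mult}
m_H=vg_H+wT,\qquad\qquad \tfrac12\big(n-n(V)\big)=\sum_Hm_H=vg+13wT.
\end{equation}

The surface $S_g/H$ is a cyclic triple cover of the sphere, so $g_H$ is its number of branch points minus $2$. For the kernel of the second coordinate, $g_H=0$, and hence $w\ge 0$. For the kernel of the first coordinate, $g_H=T+1$, and hence $v(T+1)+wT\ge 0$. Recall that $g=9T+1$. There are three cases.
\begin{itemize}
\item If $v\ge 1$, then $vg+13wT\ge g$.
\item If $v=0$, then $w\ge 1$, and $vg+13wT\ge 13T\ge g$.
\item If $v\le -1$, then $w\ge|v|+1$, and $vg+13wT\ge |v|(4T-1)+13T\ge g$.
\end{itemize}
In each case, \eqref{mult} gives $n\ge 2g+n(V)$. Since $n(V)\ge-1$, we have $n\ge 2g-1$. If the action comes from $\R^n$, then $n(V)\ge 0$, and we reach the contradiction $n\ge 2g$.
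\end{proof}

\section{the proof of theorem \ref{key}}
Let $P=\Z/3$ with a fixed generator. Give $BP$ its standard cell structure, with one cell in each dimension. We write $B_k$ for the $4k$-skeleton and $E_k\to B_k$ for its $P$-cover. The reduced integral cohomology of $B_k$ is $\Z/3$ in degrees $2,4,\dots,4k$, and is zero otherwise.

\begin{lem}\label{exponent}
For every generalized cohomology theory $\mathcal{E}$, the reduced group $\widetilde{\mathcal{E}}^0(B_k)$ is killed by $3^k$.
\end{lem}
\begin{proof}
Filter $B_k$ by its even skeleta. The successive quotients are the Moore spaces $\Sph^{2i-1}\cup_3e^{2i}$ for $1\le i\le 2k$. The ring of stable self-maps of such a space is $\Z/3$, and is detected on cohomology. Let $\iota$ be a cellular self-map of $BP$ which induces inversion on $P$. It acts on $H^{2i}(BP;\Z)$ by $(-1)^i$, and hence acts stably on the $i$th Moore space by $(-1)^i$.

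So $\widetilde{\mathcal{E}}^0(B_k)$ has an $\iota$-invariant filtration with $2k$ quotients. Each is killed by $3$, and $\iota$ acts on the $i$th one by $(-1)^i$. Since $2$ is invertible on this group, it is the direct sum of the generalized eigenspaces of $\iota$ for $1$ and $-1$. Each summand has at most $k$ nonzero filtration quotients.
\end{proof}

\subsection{An invariant of spherical fibrations}
Let $\mathcal{S}$ be the classifying space for stable oriented spherical fibrations. It is a simply connected infinite loop space, and its addition is given by the fiberwise smash product. We construct homomorphisms
\[
\mu_k:[B_k,\mathcal{S}]\to\Z/3^k
\]
which detect the codimension of a fixed set.

We use complex $K$-theory and the Adams operation $\psi^2$; see \cite{At}. Let $L$ be the line bundle associated with the $P$-cover. Then $K^1(B_k)=0$ and
\[
K^0(B_k)=\Z[L]/\big(L^3-1,\ (L-1)^{2k+1}\big).
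\]
Setting $L=\zeta$ gives a ring homomorphism to $\Z[\zeta]/(\zeta-1)^{2k+1}$ which carries $\psi^2$ to complex conjugation. The ideal $(\zeta-1)^{2k+1}$ meets $\Z$ in $3^{k+1}\Z$. We therefore have a multiplicative map
\[
\Nm:K^0(B_k)\to\Z/3^{k+1},\qquad y\mapsto y(\zeta)\,\overline{y(\zeta)}.
\]
It factors through $K^0(B_k)/3^{k+1}$, and it satisfies $\Nm(\psi^2y)=\Nm(y)$ and $\Nm(L-1)=3$.

Let $\eta$ be an oriented fibration over $B_k$ whose fiber is a pointed $2l$-sphere. The cohomology of its Thom space $\Th(\eta)$ lies in even degrees, so the Atiyah--Hirzebruch spectral sequence collapses. Hence there is a Thom class $\tau$, which freely generates $\widetilde K^*(\Th(\eta))$ over $K^*(B_k)$. Write $\psi^2\tau=\rho\tau$. The element $\rho$ has rank $2^l$, so $\Nm(\rho)\equiv 1 \pmod 3$. The units of $\Z/3^{k+1}$ which are $1$ modulo $3$ form a cyclic group of order $3^k$, generated by $4$. So we may define $\mu_k(\eta)\in\Z/3^k$ by
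\[
\Nm(\rho)=4^{\,l-\mu_k(\eta)}.
\]
Another choice of $\tau$ multiplies $\rho$ by $\psi^2(y)/y$ for a unit $y$, and this does not change $\Nm(\rho)$. Thom classes multiply under the smash product, and $\mu_k$ vanishes on trivial fibrations. Thus $\mu_k$ is a well-defined homomorphism. For $k'\le k$, the value of $\mu_{k'}$ on the restriction to $B_{k'}$ is the reduction of $\mu_k$ modulo $3^{k'}$.

\begin{prop}\label{codim}
Let $P$ act on $\Sph^{2l}$ fixing a base point. Suppose that the fixed set $F$ has the mod $3$ cohomology of a $2f$-sphere. Then for every $k$, the fibration $\eta=E_k\times_P\Sph^{2l}$ satisfies $\mu_k(\eta)\equiv l-f\pmod{3^k}$.
\end{prop}
\begin{proof}
The set $F$ may be wild, so we work with finite coefficients. Put $q=3^{k+1}$ and let $M_q=\Sph^1\cup_qe^2$. The group $\widetilde K^0(M_q)=\Z/q$ has a generator $z$ with $\psi^2z=2z$.

By the Bockstein sequences, the reduced cohomology of $F$ with coefficients in $\Z/q$ is a single copy of $\Z/q$ in degree $2f$. So the reduced integral cohomology of the finite-dimensional compact space $F\wedge M_q$ is a single copy of $\Z/q$ in degree $2f+2$. By the Atiyah--Hirzebruch spectral sequence, $\widetilde K^1(F\wedge M_q)=0$, and $\widetilde K^0(F\wedge M_q)=\Z/q$ has a generator $z'$ with $\psi^2z'=2^{f+1}z'$.

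The Thom space of $\eta$ contains $(B_k)_+\wedge F$. By the K\"unneth theorem, the source and target of the restriction map
\[
\widetilde K^0(\Th(\eta)\wedge M_q)\to\widetilde K^0\big((B_k)_+\wedge F\wedge M_q\big)
\]
are free of rank one over $K^0(B_k)/q$, with generators $\tau z$ and $z'$. Let $yz'$ be the image of $\tau z$. Applying $\psi^2$, we obtain $\rho y=2^f\psi^2(y)$ in $K^0(B_k)/q$. Hence
\begin{equation}\label{norm}
\Nm(\rho)\Nm(y)=4^f\Nm(y)\quad\text{in }\Z/3^{k+1}.
\end{equation}

We next bound the power of $3$ in $\Nm(y)$. The cokernel of the restriction map is $K^0(B_k)/(q,y)$. It embeds, as a module, in the compactly supported $K$-theory of
\[
\big(E_k\times_P(\Sph^{2l}-F)\big)\times(M_q-\{*\}).
\]
The action of $P$ on $\Sph^{2l}-F$ is free. So on this space, $L$ is pulled back from the $2l$-manifold $(\Sph^{2l}-F)/P$, and hence from the $2l$-skeleton of $BP$. In the $K$-theory of that skeleton, $(L-1)^{l+1}=0$. It follows that $y$ divides $(L-1)^{l+1}$ in $K^0(B_k)/q$, and that $\Nm(y)$ divides $3^{l+1}$ in $\Z/3^{k+1}$.

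For $k>l$, equation \eqref{norm} now gives $\Nm(\rho)\equiv 4^f\pmod{3^{k-l}}$. This means that $\mu_k(\eta)\equiv l-f\pmod{3^{k-l-1}}$. The invariants $\mu_k$ are compatible with restriction, so we conclude by letting $k$ tend to infinity.
\end{proof}

Suspend the action of $G$ on $\Sph^n$ once or twice, so that the sphere has even dimension and a global fixed point. This does not change the numbers $m(\sigma)$. The Borel construction is an oriented spherical fibration, since $G$ is perfect. Let $\xi\in[BG,\mathcal{S}]$ be its stable class. An element $\sigma$ of order $3$ gives a map $B_k\to BG$, and Proposition \ref{codim} says that
\begin{equation}\label{detect}
\mu_k(\sigma^*\xi)\equiv m(\sigma)\pmod{3^k}.
\end{equation}

\subsection{The Madsen--Weiss space}
Let $X=\Omega^\infty\mathrm{MTSO}(2)$. Here $\mathrm{MTSO}(2)$ is the Thom spectrum of the negative of the universal oriented plane bundle. The Pontryagin--Thom construction assigns to a smooth bundle of closed oriented surfaces a homotopy class of maps from its base to $X$; see \cite{MT,GMTW}. This assignment is natural in the base and takes fiberwise disjoint unions to sums. The group $\pi_0X\cong\Z$ records half the Euler characteristic of the fiber. Let $X_g$ be the component corresponding to $S_g$. The following is the theorem of Madsen--Weiss \cite{MW}, combined with homological stability.

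\begin{thm}[Madsen--Weiss]\label{mw}
The map $BG\simeq B\Diff_+(S_g)\to X_g$ is an isomorphism on integral homology in degrees at most $(2g-2)/3$.
\end{thm}

Put $J=3a$, and let $\mathcal{S}'$ be the Postnikov section of $\mathcal{S}$ with homotopy groups in degrees at most $4J$. It is again an infinite loop space, and $[B_k,\mathcal{S}']=[B_k,\mathcal{S}]$ for $k\le J$. We have $4J+1\le(2g-2)/3$. So by Theorem \ref{mw} and obstruction theory, the image of $\xi$ in $[BG,\mathcal{S}']$ extends to a map
\[
\theta:X_g\to\mathcal{S}'.
\]
Consider the abelian group $\Lambda=[B_J,X]$, its subgroup $\Lambda_0$ of maps into the identity component, and the coset $\Lambda_g=[B_J,X_g]$. For $k\le J$, define
\[
\varphi_k:\Lambda_g\to\Z/3^k,\qquad\varphi_k(x)=\mu_k\big(\theta\circ x|_{B_k}\big).
\]
The map $\theta$ need not respect sums, so $\varphi_k$ need not be affine. However, it is polynomial in the following sense. For $\delta\in\Lambda_0$, write $\Delta_\delta\varphi(x)=\varphi(x+\delta)-\varphi(x)$.

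\begin{lem}\label{differences}
For $1\le k\le J$ and $\gamma_1,\dots,\gamma_k\in\Lambda_0$, we have $\Delta_{3\gamma_1}\cdots\Delta_{3\gamma_k}\varphi_k=0$.
\end{lem}
\begin{proof}
By Lemma \ref{exponent}, each $3\gamma_i$ is null-homotopic on $B_1$. So it factors through a pointed map $\delta_i:C\to X$, where $C=B_J/B_1$. Apart from the base point, the cells of $C$ have dimension at least $5$. Given $x\in\Lambda_g$, define $\Theta\in[B_J\times C^k,\mathcal{S}']$ by
\[
\Theta(b,c_1,\dots,c_k)=\theta\big(x(b)+\delta_1(c_1)+\dots+\delta_k(c_k)\big).
\]
Let $e_i$ be the self-map of $B_J\times C^k$ which replaces $c_i$ by the base point. Under the stable splitting of a product, the operator $\prod_i(e_i^*-1)$ is, up to sign, the projection onto the summand coming from $(B_J)_+\wedge C^{\wedge k}$. This space is $(5k-1)$-connected, whereas $B_k$ has dimension $4k$. Hence $\prod_i(e_i^*-1)\Theta$ pulls back to zero under the diagonal map $B_k\to B_J\times C^k$. Applying the homomorphism $\mu_k$ to this pullback gives $\pm\Delta_{3\gamma_1}\cdots\Delta_{3\gamma_k}\varphi_k(x)$.
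\end{proof}

Let $\Sigma$ be a closed oriented surface, possibly disconnected, with a smooth action of $P$ that has finitely many fixed points. The bundle $E_J\times_P\Sigma$ defines a class $[\Sigma]\in\Lambda$. We call $(\chi(\Sigma),r_1,r_2)$ the \emph{data} of $\Sigma$, where $\chi(\Sigma)$ is the Euler characteristic and $r_1,r_2$ count the two kinds of fixed points as before. The next lemma is an equivariant form of Reinhart's vector field cobordism \cite{Rei}.

\begin{lem}\label{cobordism}
If $\Sigma$ and $\Sigma'$ have the same data, then $[\Sigma]=[\Sigma']$.
\end{lem}
\begin{proof}
Match the fixed points of $\Sigma$ and $\Sigma'$ according to their rotations. Remove invariant disks around them, and join the matched boundary circles of $\Sigma$ and $-\Sigma'$ by annuli. This gives a closed oriented surface with a free action of $P$. The oriented bordism group $\Omega_2(BP)$ is zero, so this surface bounds a compact oriented $3$-manifold $W_0$ with a free action. After taking connected sums in the quotient, we may assume that $W_0/P$ is connected. Attach a solid cylinder $D^2\times[0,1]$ along each annulus. The result is an oriented $P$-cobordism $W$ from $\Sigma$ to $\Sigma'$.

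Choose an invariant vector field near $\partial W$ and near the cylinders which points inward along $\Sigma$, outward along $\Sigma'$, and in the $[0,1]$ direction on the cylinders. Extend it over $W_0/P$ with isolated zeros. By the Poincar\'e--Hopf theorem, the sum of the indices in $W$ is $\pm(\chi(W)-\chi(\Sigma))$. This is zero, since $2\chi(W)=\chi(\Sigma)+\chi(\Sigma')$. The sum of the indices in the connected manifold $W_0/P$ is then also zero, so the zeros can be cancelled.

We obtain an invariant splitting of $TW$ as the sum of a trivial line and an oriented plane bundle. On the boundary, the plane bundle is $T\Sigma\sqcup T\Sigma'$. The Pontryagin--Thom construction for $E_J\times_PW$, with this splitting, is a homotopy from $[\Sigma]$ to $[\Sigma']$.
\end{proof}

Let $\beta\in\Lambda$ be the class of the $2$-sphere with a rotation of order $3$. Its data are $(2,1,1)$. Let $\alpha_1,\alpha_2\in\Lambda_0$ be the classes of the torus $\mathbb{C}/\Z[\zeta]$ with multiplication by $\zeta$ and by $\zeta^2$. Their data are $(0,3,0)$ and $(0,0,3)$. For $(i,j)\in\Z^2$, put
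\[
x(i,j):=(1-g)\beta+3(T+i)\alpha_1+3(T+j)\alpha_2\ \in\Lambda_g.
\]

Let $\sigma$ be admissible of type $(i,j)$. The disjoint union of $(S_g,\sigma)$ with $g-1=9T$ rotating spheres has data $(0,\,9(T+i),\,9(T+j))$. These are also the data of a disjoint union of $3(T+i)$ tori of the first kind and $3(T+j)$ of the second. By Lemma \ref{cobordism}, the class of $(S_g,\sigma)$ is $x(i,j)$. Together with \eqref{detect}, this gives
\begin{equation}\label{congruence}
m(\sigma)\equiv\varphi_k(x(i,j))\pmod{3^k}\qquad\text{for all }k\le J.
\end{equation}

\subsection{Finite differences}
Since $0\le m(\sigma)\le g<3^J$, the congruence \eqref{congruence} shows that $m(\sigma)$ depends only on the type of $\sigma$. We denote it by $m(i,j)$, for $(i,j)\in D$. Replacing $\sigma$ by $\sigma^{-1}$ shows that $m(i,j)=m(j,i)$.

A unit step in $i$ or $j$ changes $x(i,j)$ by $3\alpha_1$ or $3\alpha_2$. So Lemma \ref{differences} says that all differences of total order $k$ of the function $(i,j)\mapsto\varphi_k(x(i,j))$ vanish on $\Z^2$.

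\begin{lem}\label{affine}
There are integers $c_0,c_1$ such that $m(i,j)=c_0+c_1(i+j)$ on $D$.
\end{lem}
\begin{proof}
Consider a difference of $m$ of total order $J$ which involves only points of $D$. By \eqref{congruence}, it is divisible by $3^J$. Its absolute value is at most $2^Jg$, and
\[
2^Jg=8^a(3^a+1)<27^a=3^J.
\]
So it is zero. By Newton's formula, $m$ agrees on $D$ with an integer combination of the polynomials $\binom{i}{k}\binom{j}{l}$ with $k+l<J$. Let $e$ be the total degree of this combination, and suppose that $e\ge 2$. Choose $k+l=e$ such that the coefficient $c$ of $\binom{i}{k}\binom{j}{l}$ is nonzero.

Put $s=\lfloor T/J\rfloor$. Take the difference of $m$ at the origin, of order $k$ in $i$ and order $l$ in $j$, using steps of length $s$. It involves only points of $D$, and it equals $cs^e$. Hence $s^e\le 2^eg$, and so $s\le 2\sqrt g$. But for $a=12$, we have $s=1640$ and $2\sqrt g<1459$. Each time $a$ increases by one, $s$ more than doubles and $\sqrt g$ less than doubles. This contradiction shows that $e\le 1$. The two slopes are equal by symmetry.
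\end{proof}

It remains to find the constants $c_0$ and $c_1$. We do this by evaluating $\varphi_a$ at two points outside $D$, which do not correspond to elements of $G$.

\begin{proof}[Proof of Theorem \ref{key}]
Consider the function
\[
\Z^2\to\Z/3^a,\qquad(i,j)\mapsto\varphi_a(x(i,j))-c_0-c_1(i+j).
\]
All of its differences of total order $a$ vanish. It is zero on $D$, by \eqref{congruence} and Lemma \ref{affine}. Since $T\ge a$, Newton's formula shows that it is zero on all of $\Z^2$.

Now we use the hypothesis $g-1=3^a$. It gives
\[
x(-T,-T)=-3^a\beta,\qquad\qquad x(2T,-T)=3^a(\alpha_1-\beta).
\]
By Lemma \ref{exponent}, both classes are homotopic to constant maps on $B_a$. So $\varphi_a$ vanishes on both of them, and we obtain
\[
c_0-2c_1T\equiv 0\equiv c_0+c_1T\pmod{9T}.
\]
Subtracting shows that $c_1=3v$ for an integer $v$. The first congruence then gives $c_0=6vT+9wT$ for an integer $w$. By \eqref{RH},
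\[
m(i,j)=3v(2T+i+j)+9wT=v\big(g-h(\sigma)\big)+w(g-1).\qedhere
\]
\end{proof}

\begin{rem}
The essential use of the form of $g$ is in this last step. If $g-1$ is only divisible by a large power of $3$, then the constant term is only shown to be divisible by that power. The argument does not then exclude an action in which all admissible elements have fixed sets of the same codimension, smaller than $2g$. This is the obstacle to extending Theorem \ref{main} to other genera.
\end{rem}

\end{document}
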